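# The sharp threshold for the Kob–Andersen model in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Kob–Andersen lattice gas on $\mathbb Z^d$, a particle may jump to a vacant neighbouring site only if it has at least $r$ vacant neighbours both before and after the jump. This is a standard model of the liquid-glass transition, and the conservative counterpart of $r$-neighbour bootstrap percolation. Toninelli, Biroli and Fisher predicted in 2004 that, for $d=r=2$, its self-diffusion coefficient is $\exp(-(\pi^2/9+o(1))/p)$ as the density $p$ of vacancies tends to zero.

We prove this prediction, and we determine the corresponding asymptotics for every $d\ge r\ge2$. The self-diffusion coefficient and the bulk diffusion coefficient are both
$$\bigg(\exp_{(r-1)}\frac{\lambda(d,r)+o(1)}{p^{1/(d-r+1)}}\bigg)^{-d},$$
where $\lambda(d,r)$ is the sharp threshold constant of bootstrap percolation. The main step is to construct droplets that are essentially as likely as the critical droplets of the bootstrap process, and that can travel without creating a single vacancy.

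## 1. Introduction

This paper determines how slowly particles diffuse in the Kob–Andersen model of a dense liquid. We show that, in every dimension, the answer is given by the sharp threshold for bootstrap percolation.

In the $r$-neighbour bootstrap process one starts from a set $A\subset\mathbb Z^d$ of infected sites, and repeatedly infects each site that has at least $r$ infected neighbours. The resulting set is denoted by $[A]$. Under $\mathbb P_p$ the set $A$ is *$p$-random*: it contains each site independently with probability $p$. For $d\ge r\ge2$, the critical probability for infecting all of $[n]^d$ is
$$p_c\big([n]^d,r\big)=\bigg(\frac{\lambda(d,r)+o(1)}{\log_{(r-1)}n}\bigg)^{d-r+1}.\tag{1}$$
Here $\log_{(k)}$ and $\exp_{(k)}$ denote $k$-fold iterates, and $\lambda(d,r)$ is defined in (5) below. After work of Aizenman and Lebowitz [1], Cerf and Cirillo [6] and Cerf and Manzo [7], this was proved by Holroyd [13] for $d=r=2$, where $\lambda(2,2)=\pi^2/18$, and by Balogh, Bollobás, Duminil-Copin and Morris [2, 3] in general. In two dimensions the order of the second term was found by Gravner and Holroyd [9] and by Hartarsky and Morris [11], and its constant was identified by Hartarsky and Teixeira [12].

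A main reason for seeking such precise results is their relevance to kinetically constrained models of glasses. In these models the infected sites are vacancies, and a site can be updated only if it has enough vacant neighbours. Bootstrap percolation gives a lower bound on their time scales. The difficulty is to decide whether this bound is attained, since the dynamics must stay in equilibrium and so cannot empty a large region. For the two-neighbour Fredrickson–Andersen model, in which vacancies can be created and destroyed, Hartarsky, Martinelli and Toninelli [10] showed that the density of critical droplets does give the time scale to leading order.

In a liquid the number of particles is conserved. Kob and Andersen [14] introduced the following model in 1993 to take this into account. Let $A$ be the set of vacant sites, and suppose that every other site holds one particle. An edge $yz$ is *legal* for $A$ if exactly one of $y,z$ is vacant, and each of $y,z$ has at least $r-1$ neighbours in $A\setminus\{y,z\}$. The contents of the ends of each legal edge are exchanged at rate one. Each $\mathbb P_p$ is reversible for these dynamics. The original model is the case $d=r=3$.

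Transport in the model is measured by two quantities, defined precisely in Section 3. The *self-diffusion coefficient* $D_s(p)$ is the diffusivity of a tagged particle, and the *bulk diffusion coefficient* $D_b(p)$ is the diffusivity of the density, as given by the Green–Kubo formula.

Simulations in [14] suggested that $D_s$ vanishes at a positive value of $p$. Toninelli, Biroli and Fisher [20, 21] showed that there is no ergodicity-breaking transition, and predicted that $p\log D_s\to-\pi^2/9$ when $d=r=2$. Blondel and Toninelli [5] proved that $D_s>0$. Building on work of Martinelli, Shapira and Toninelli [15] on the relaxation time, Ertul and Shapira [8] then proved that
$$\frac{c}{p^{1/(d-1)}}\le\log\frac1{D_s}\le\frac{C(\log(1/p))^2}{p^{1/(d-1)}}\quad(r=2),\qquad\log_{(r-1)}\frac1{D_s}=\frac{\Theta(1)}{p^{1/(d-r+1)}}\quad(r\ge3).\tag{2}$$
Shapira [17] obtained similar bounds for $D_b$. Thus (2) does not give the order of $\log(1/D_s)$ when $r=2$, and to our knowledge the leading constant was not known in any case. We determine it in all of them.

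**Theorem 1.1.** *Let $d\ge r\ge2$, and let $D$ be either $D_s$ or $D_b$. Then, as $p\to0$,*
$$D(p)=\bigg(\exp_{(r-1)}\frac{\lambda(d,r)+o(1)}{p^{1/(d-r+1)}}\bigg)^{-d}.$$

The exponent $d$ matters only when $r=2$. For the original model, the theorem says that $p\log\log(1/D)\to\lambda(3,3)\approx0.4039$. In two dimensions we obtain an error term that is within a logarithmic factor of the second term for bootstrap percolation.

**Theorem 1.2.** *Let $d=r=2$, and let $D$ be either $D_s$ or $D_b$. There exists $C>0$ such that, for all sufficiently small $p$,*
$$\frac{\pi^2}{9p}-\frac C{\sqrt p}\le\log\frac1{D(p)}\le\frac{\pi^2}{9p}+\frac{C(\log(1/p))^{3/2}}{\sqrt p}.$$

The upper bounds on $D$ follow quickly from [2] and [11], using a test function of the kind found in [8, 17]. The new content is in the lower bounds, which draw on several earlier ideas. Mobile groups of vacancies were used for non-cooperative models by Bertini and Toninelli [4], and were proposed for the present model in [20, 21]. The comparison with a walk on a percolation cluster of good blocks comes from [5, 8]. The idea of a droplet whose core can move inside it, at every scale, is due to [10].

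The proof in [10] rests on Poincaré inequalities for dynamics that resample whole blocks, and these are not available when particles are conserved. We work instead with permutations of the sites, and the main estimates become deterministic.

Section 2 sketches the argument, and Section 3 collects definitions and tools. Section 4 contains two general lemmas, which bound $D$ from above and from below. We construct the mobile droplets for $r=2$ in Section 5 and for $r\ge3$ in Section 6. The theorems are deduced in Section 7, and Section 8 lists some questions.

## 2. An outline of the proof

A legal move does not change $[A]$. A particle is therefore trapped in its component of the local bootstrap closure, and this component is small unless a critical droplet is nearby. It follows that $D$ is at most roughly the density of critical droplets, which is $n^{-d}$ for the value of $n$ that solves (1).

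For the lower bound we need a droplet of about the same density that can carry a particle from one block of space to the next. Any sequence of moves permutes the contents of the sites, and every permutation preserves $\mathbb P_p$. The cost of a family of such sequences is therefore controlled by the *number of permutations* that it passes through (Lemma 4.2). So we must move the droplet using few permutations, although the positions of its vacancies are random.

When $r=2$ we use a sequence of nested cubes. Each cube is moved by the one inside it, which travels around it and shifts its contents one transposition at a time. The inner cube can travel as long as it does not meet a double gap. Double gaps do appear while the contents are being shifted, but only a bounded number at any moment, and the inner cube plugs them using spare vacancies that it carries. Six spare vacancies per level suffice. Each level then costs a factor polynomial in $1/p$, and in two dimensions about $p^{-1/2}$ levels are enough.

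When $r\ge3$ a critical droplet has some side length $L$ that is at least exponentially large, and it has probability $\exp(-L^{1+o(1)})$. For $r=3$ an empty cube of side $L$ is too unlikely. We use instead a *cross* of $d$ thin empty bars of length $L$, attached to a small empty store in which particles can be parked. Each bar can slide sideways with the help of the others, so the cross can reach every nearby site. Two crosses can then move each other in turn.

## 3. Basic facts and definitions

Fix $d\ge r\ge2$. Implicit constants depend only on $d$, and $p$ is always sufficiently small. We put $q=-\log(1-p)\ge p$ and $\kappa=d-r+1$. Distances and diameters are measured in the $\ell^\infty$ norm, whereas adjacency and connectivity refer to the nearest-neighbour graph. Boxes are axis-parallel, and their side lengths count sites.

### 3.1. The diffusion coefficients

For an edge $e$, let $\tau_e$ be the transposition of its ends. A function $f(A)$ is *local* if it depends on finitely many sites. A *coordinate function* is a function of the form $F(x,A)=x_1+f(A-x)$, defined for $x\notin A$, with $f$ local. Put
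$$\nabla_eF(x,A)=\mathbf 1\{e\text{ is legal for }A\}\big(F(\tau_ex,\tau_eA)-F(x,A)\big).$$
The self-diffusion coefficient is given by the variational formula [5, 18]
$$D_s(p)=\inf_F\sum_e\mathbb E_p\big[(\nabla_eF(0,A))^2\,\big|\,0\notin A\big].\tag{3}$$

Similarly, for local $f$, consider the formal sum $\Gamma(A)=\sum_{x\notin A}x_1+\sum_xf(A-x)$. Its increments $\nabla_e\Gamma(A)=\mathbf 1\{e\text{ is legal for }A\}(\Gamma(\tau_eA)-\Gamma(A))$ are well defined. The Green–Kubo coefficient is [17, 19]
$$D_b(p)=\frac1{2p(1-p)}\inf_f\sum_{i=1}^d\mathbb E_p\big[(\nabla_{\{0,e_i\}}\Gamma)^2\big].\tag{4}$$
Other normalisations differ by constant factors, which do not affect our results.

### 3.2. Bootstrap percolation

For $k\ge1$, let $\beta_k(u)$ be the positive root of
$$\beta^2=\big(1-(1-u)^k\big)\beta+u(1-u)^k,$$
and let $g_k(z)=-\log\beta_k(1-e^{-z})$. The function $g_k$ is positive and decreasing, and the constant in (1) is
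$$\lambda=\lambda(d,r)=\int_0^\infty g_{r-1}(z^\kappa)\,dz<\infty;\tag{5}$$
see [3]. Since $\beta_1(u)\ge u$, we have $g_1(q)\le\log(1/p)$. These functions arise through the following estimate from [3, 13].

**Lemma 3.1.** *Let $U_1,\dots,U_{n+1}$ and $U_t^j$, for $1\le t\le n$ and $1\le j\le k-1$, be independent events, each of probability $1-e^{-z}$. With probability at least $e^{-(n+1)g_k(z)}$, for every $t\le n$ one of the events $U_t,U_{t+1},U_t^1,\dots,U_t^{k-1}$ occurs.*

*Proof.* Let $y_n$ be the probability in question, with $y_{-1}=y_0=1$, and put $u=1-e^{-z}$. If none of $U_1,U_1^1,\dots,U_1^{k-1}$ occurs then $U_2$ must occur, and this settles the case $t=2$ as well. Hence $y_n=(1-(1-u)^k)y_{n-1}+u(1-u)^ky_{n-2}$, and so $y_n\ge\beta_k(u)^{n+1}$ by induction. ∎

We quote two deeper results, which are used only for the upper bounds on $D$. The first is the form in which the lower bound in (1) is proved in [2].

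**Theorem 3.2** (Balogh, Bollobás, Duminil-Copin and Morris). *For each $\varepsilon\in(0,\lambda)$ there exists $C>0$ such that the following holds. If $p\le((\lambda-\varepsilon)/\log_{(r-1)}n)^\kappa$, then with probability tending to one as $n\to\infty$, every connected component of $[A\cap[n]^d]$ has diameter at most $C\log n$.*

The second combines Theorem 2.1 and Lemma 3.9 of [11]. A rectangle $R$ is *internally filled* if $[A\cap R]=R$.

**Theorem 3.3** (Hartarsky and Morris). *Let $d=r=2$. A rectangle whose longer side lies between $\frac1{4q}\log\frac1q$ and $\frac1{2q}\log\frac1q$ is internally filled with probability at most $\exp(-\pi^2/(9q)+O(q^{-1/2}))$.*

### 3.3. Realising permutations

All permutations of $\mathbb Z^d$ will have finite support. A permutation $\pi$ carries the content of $x$ to $\pi x$, so it turns a set $V$ of vacancies into $\pi V$. A transposition is *allowed* for $V$ if it is $\tau_e$ for an edge $e$ that is legal for $V$, or if it swaps two elements of $V$. A transposition of the second kind does not change the configuration.

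**Definition 3.4.** A *path* for $V$ is a sequence of permutations $\pi_0,\dots,\pi_k$ such that each $\pi_i\pi_{i-1}^{-1}$ is a transposition allowed for $\pi_{i-1}V$. We say that $V$ *realises* $\pi$ if there is a path for $V$ from the identity to $\pi$. It does so *within* a set $\Pi$ if all terms of the path lie in $\Pi$.

Paths can be reversed and concatenated. We shall also use the following two facts.

- *Monotonicity.* A path for $V$ is a path for every $V'\supset V$. Indeed, when vacancies are added, a legal edge either stays legal or has both ends vacant.
- *Conjugation.* If $x,y\notin V$, if $V$ realises $\pi$, and if $\pi V$ realises $(\pi x\ \pi y)$, then $V$ realises $(x\ y)$. Indeed, the transposition preserves $\pi V$, so the first path can be run backwards after it.

### 3.4. Stores

A box is *thick* if all its sides have length at least two. A *store* is a thick box $W$ together with a set $P\subset W$ of *bays*, which are at distance at least four from each other and from the complement of $W$. A *territory* is a finite connected union of thick boxes, one of which is $W$.

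If $K$ is a territory, then $K\setminus P$ is connected, since a walk can go around a bay. Moreover, every site of $K\setminus P$ has at least $d$ neighbours in $K\setminus P$. Indeed, a site adjacent to a bay has $2d-1$ such neighbours, and any other site has at least $d$ in its own thick box.

Suppose that $V\supset W\setminus P$ and $K\supset W$. A *clearing* of $K$ is a permutation, supported in $K$, that maps $K\setminus V$ into $P$. Thus it parks all the particles of $K$ in the bays. Note that the identity is a clearing of $W$.

**Lemma 3.5.** *Let $K$ be a territory, and let $S$ be a set of sites, each in or adjacent to $K$, with $|(K\cup S)\setminus V|<|P|$. Suppose that the $r$-neighbour process, started from $V\cup K$ and allowed to infect only sites of $S$, infects all of $S$. Then any clearing of $K$ is joined to any clearing of $K\cup S$ by a path for $V$ whose terms are supported in $K\cup S$.*

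*Proof.* Start from a clearing of $K$, and take the sites $y\in S\setminus(V\cup K)$ in the order in which they are infected. No such site is adjacent to a bay. So when its turn comes, $y$ has at least $r$ vacant neighbours, and one of them lies in $K\setminus P$. The particle at $y$ can therefore enter $K\setminus P$.

It can then walk through $K\setminus P$, since both ends of each edge that it uses have at least $d-1\ge r-1$ other vacant neighbours. Finally it can enter any vacant bay. In this way we reach some clearing of $K\cup S$.

In the same way, any parked particle can be moved to any vacant bay. Since there is always a vacant bay, the parked particles can be rearranged arbitrarily. The vacancies can also be permuted arbitrarily, so we can reach every clearing of $K\cup S$. ∎

If $\pi$ is a clearing of $K$ and $x,y\in K\setminus V$, then $\pi\circ(x\ y)$ is also a clearing of $K$. The case $S=\emptyset$ of the lemma, together with conjugation, therefore gives the following.

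**Corollary 3.6.** *If $V$ realises a clearing of a territory $K$ with $|K\setminus V|<|P|$, then $V$ realises $(x\ y)$ for all distinct $x,y\in K\setminus V$.*

## 4. The key lemmas

We begin with the upper bound on $D$. For $\ell\ge2$, let $\mathcal B_\ell$ be the event that $[A\cap[-3\ell,3\ell]^d]$ has a connected component of diameter at least $\ell$.

**Lemma 4.1.** *Both $D_s$ and $D_b$ are $O\big(p^{-1}\ell^{2d+2}\,\mathbb P_p(\mathcal B_\ell)\big)$.*

*Proof.* For $x\notin A$, let $C_x(A)$ be the component of $x$ in $[A\cap(x+[-\ell,\ell]^d)]$, or $\{x\}$ if $x$ is not in this set. Then $F(x,A)=\min\{y_1:y\in C_x(A)\}$ is a coordinate function.

Let $e=\{0,e_i\}$ be legal for $A$. We always have $|\nabla_eF(x,A)|\le\ell+1$, and $\nabla_eF(x,A)=0$ if $\|x\|_\infty>\ell+1$. We claim that $\nabla_eF(x,A)=0$ for the remaining $x$ too, unless $\mathcal B_\ell$ occurs.

Put $\Lambda=[-3\ell,3\ell]^d$. The particle on $e$ has at least $r$ vacant neighbours before and after the move. Hence $[A\cap\Lambda]=[\tau_eA\cap\Lambda]$, and this set contains both ends of $e$. Each of its components $C$ satisfies $C=[A\cap C]=[\tau_eA\cap C]$, because a site is infected by sites of its own component. If $\mathcal B_\ell$ fails and $x\in C$, it follows that $C_x(A)=C=C_{\tau_ex}(\tau_eA)$. If $x$ lies in no component, then both sets equal $\{x\}$. This proves the claim.

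The bound on $D_s$ now follows from (3) and translation invariance. For $D_b$, use $\Gamma(A)=\sum_{x\notin A}F(x,A)$ in (4). By the above, $|\nabla_e\Gamma|=O(\ell^{d+1})\mathbf 1_{\mathcal B_\ell}$. ∎

The next definition describes what we need for a lower bound. Let $B_0$ be a cube of side $L$ containing the origin, and tile $\mathbb Z^d$ with the *blocks* $B_z=Lz+B_0$. Let $\varepsilon_0>0$ be a sufficiently small absolute constant.

An *$(L,\rho,\Delta)$-scheme* consists of a random environment $\xi$ that determines a set of *good* points $z\in\mathbb Z^d$ and, for each good $z$, a site $x_z\in B_z$ and a probability measure $\nu_z$ on sets $A\not\ni x_z$. We require the following.

- **(S1)** Each $z$ is good with probability at least $1-\varepsilon_0$. These events are independent for any family of points at pairwise distance greater than $10$.
- **(S2)** For each $z$, we have $\mathbb E[\mathbf 1\{z\text{ is good}\}\,\nu_z]\le\rho^{-1}\mathbb P_p$ as measures.
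- **(S3)** For each pair of adjacent points $z,z'$ there is a deterministic set $\Pi$ of at most $\Delta$ permutations, supported in $Lz+[-4L,4L]^d$, with the following property. If $z$ and $z'$ are good, then there is a permutation $\pi=\pi(\xi)$ that takes $x_z$ to $x_{z'}$ and $\nu_z$ to $\nu_{z'}$, and $\nu_z$-almost every $A$ realises $\pi$ within $\Pi$.

One should think of $\nu_z$ as the equilibrium measure given that $B_z$ holds a droplet, which carries the tagged particle at $x_z$.

**Lemma 4.2.** *If an $(L,\rho,\Delta)$-scheme exists, then both $D_s$ and $D_b$ are at least $c\rho L^{-2d}\Delta^{-2}$, where $c=c(d)>0$.*

*Proof.* Let $F(x,A)=x_1+f(A-x)$ be a coordinate function, and put
$$\Phi(x,A)=\mathbf 1\{x\notin A\}\sum_{e\subset x+[-8L,8L]^d}(\nabla_eF(x,A))^2.$$
We first show that
$$\mathbb E_p\Phi(0,A)\ge\frac{\rho}{256\,L^d\Delta^2}.\tag{6}$$

Consider the square $[n]^2\times\{0\}^{d-2}$. Suppose that it has fewer than $n/2$ disjoint left-right crossings by good points. By Menger's theorem and planar duality, it then has a self-avoiding top-bottom path, with diagonal steps permitted, that contains fewer than $n/2$ good points. If this path has $k\ge n$ points, then at least $k/2$ of them are bad, and among these we can choose at least $k/882$ at pairwise distance greater than $10$. By (S1), this has probability at most $n\sum_{k\ge n}16^k\varepsilon_0^{k/882}$, which is less than $1/2$ for large $n$.

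For good $z$, let $\psi(z)=\int F(x_z,A)\,d\nu_z$. We have $|\psi(z)-Lz_1|\le L+\|f\|_\infty$, so for large $n$ the function $\psi$ changes by at least $n/2$ along each crossing. The square has at most $2n^2$ edges. Hence some adjacent pair $z,z'$ satisfies
$$\mathbb E\big[\mathbf 1\{z,z'\text{ good}\}\,|\psi(z')-\psi(z)|\big]\ge\frac1{16}.\tag{7}$$

Suppose that $z$ and $z'$ are good, and take $\pi$ and $\Pi$ from (S3). Then
$$\psi(z')-\psi(z)=\int\big(F(\pi x_z,\pi A)-F(x_z,A)\big)\,d\nu_z.$$
By erasing loops, we may assume that the path realising $\pi$ visits each element of $\Pi$ at most once. Each step is either a legal move or leaves the configuration unchanged. So, by Cauchy–Schwarz,
$$\big(F(\pi x_z,\pi A)-F(x_z,A)\big)^2\le\Delta\sum_{\sigma\in\Pi}\sum_{x\in B_z}\Phi(\sigma x,\sigma A).$$
The right-hand side does not depend on $\xi$. Since $\mathbb P_p$ is invariant under permutations and translations, its $\mathbb P_p$-expectation is at most $\Delta^2L^d\,\mathbb E_p\Phi(0,A)$. Now (6) follows from (7), Jensen's inequality and (S2).

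The bound on $D_s$ is immediate from (3) and (6). Given $\Gamma$ as in (4), the difference $F(x,A)=\Gamma(A)-\Gamma(A\cup\{x\})$ is a coordinate function. An edge that is legal for $A$ is either legal for $A\cup\{0\}$ or has both ends in this set. Hence
$$|\nabla_eF(0,A)|\le|\nabla_e\Gamma(A)|+|\nabla_e\Gamma(A\cup\{0\})|.$$
It follows that $\mathbb E_p\Phi(0,A)=O(L^d/p)\sum_i\mathbb E_p[(\nabla_{\{0,e_i\}}\Gamma)^2]$, and (6) gives the bound on $D_b$. ∎

## 5. Nested droplets

Throughout this section $r=2$, and
$$M=\Big\lceil\big(p^{-1/(d-1)}\log(1/p)\big)^{1/2}\Big\rceil.$$
We shall prove the following bound.

**Proposition 5.1.** *If $r=2$ and $D\in\{D_s,D_b\}$, then $\log(1/D)\le d\lambda p^{-1/(d-1)}+O(M\log(1/p))$.*

### 5.1. Tracks and droplets

Put $a_0=\lceil100M^{1/d}\rceil$, and define
$$m_n=\min\{M,\lfloor a_n/10\rfloor\},\qquad a_{n+1}=a_n+m_n,\qquad w_n=a_n-m_n-3,\qquad Q_n=[-a_n,a_n]^d.$$
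Let $N$ be minimal such that $a_N\ge M^2$, and note that $N\le M+O(\log M)\le2M$.

We regard $Q_0$ as a store with bays $P=(4\mathbb Z)^d\cap[-a_0+4,a_0-4]^d$, so that $|P|\ge(a_0/3)^d\ge1000M$. Choose sets $P\supset H_0\supset\dots\supset H_N=\{h_*\}$ with $|H_n\setminus H_{n+1}|=6$ for each $n<N$. Since $a_0$ is large,
$$|H_0|+3(2a_0+1)^{d-1}<|P|.\tag{8}$$

**Definition 5.2.** Let $R=\prod_iI_i$ be a box containing $Q_{n+1}$. Its *$(n,w)$-gates* in direction $i$ are the sets
$$\{x:x_i=t\text{ and }|x_j|\le w\text{ for all }j\ne i\},\qquad t\in I_i\setminus[-a_n,a_n],$$
listed in increasing order of $t$. A gate is *open* if it meets $V$. The set $V$ has an *$(n,w)$-track* in $R$ if, in each of the $d$ lists, the first and last gates are open and at least one of any two consecutive gates is open.

The set $V$ has an *$n$-droplet* if $V\supset Q_0\setminus H_n$ and, for each $k<n$, it has a $(k,w_k)$-track in $Q_{k+1}$.

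Note that the gates with $t=\pm(a_n+1)$ count as consecutive. An $n$-droplet places no condition on the sites of $H_n$, which form its cargo. An $(n+1)$-droplet consists of an $n$-droplet, a track around it, and six *spare* vacancies at the sites of $H_n\setminus H_{n+1}$. We also speak of droplets centred at other sites.

Given $n$ and a unit vector $u\in\{\pm e_1,\dots,\pm e_d\}$, let
$$S_t=\{x\in Q_n+\mathbb Zu:\langle x,u\rangle=t\}$$
be the *slices* in direction $u$. The *step* $\sigma_n$ in direction $u$ is the permutation that translates $Q_n$ by $u$, and translates $S_{a_n+1}$ onto $S_{-a_n}$.

**Lemma 5.3.** *There are sets of permutations $\Pi_0,\dots,\Pi_N$, with $\log|\Pi_n|=O(M\log M)$, such that the following holds for every $u$ and every $V$ that has an $n$-droplet.*

*(a) Let $j\in\{1,2\}$ and $v\in V\cap S_{a_n+j}$. Then $V$ realises $(x\ h)$ within $\Pi_n$, for every $x\in(S_{a_n+1}\cup S_{a_n+j})\setminus\{v\}$ and every $h\in H_n$.*

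*(b) Suppose that $V$ contains a site of $S_{a_n+1}$, or a site of each of $S_{-a_n-1}$ and $S_{a_n+2}$. Then $V$ realises $\sigma_n$ within $\Pi_n$.*

*Call the one or two vacancies named in the hypothesis the* helpers. *In both parts, the terms of the path are supported in the smallest box containing $Q_n$ and the helpers.*

### 5.2. Proof of Lemma 5.3

We use induction on $n$. Suppose first that $n=0$, and let $R$ be the smallest box containing $Q_0$ and the helpers. A slice adjacent to an infected box is filled by the two-neighbour process if that slice, or the next one, contains an infected site. So by (8) and Lemma 3.5, applied to one slice at a time, $V$ realises every clearing of $R$. Part (a) follows from Corollary 3.6 applied to $V\setminus\{x,h\}$, and monotonicity.

For (b), note that $\sigma_0V$ has a $0$-droplet centred at $u$. The images of the helpers lie in slices at distance one or two from $Q_0+u$, and together with this cube they span the same box $R$. Thus $\sigma_0V$ realises a clearing of $R$ into the bays $P+u$. The parked particles are isolated, so each can then move by $-u$. Let $\pi$ be the resulting permutation. Then $\pi\sigma_0$ is a clearing of $R$ for $V$, so $V$ realises it. Running the path to $\pi$ backwards, we see that $V$ realises $\sigma_0$.

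We may take $\Pi_0$ to consist of all permutations of $[-a_0-2,a_0+2]^d$. This cube has $O(M)$ sites.

Now assume that the lemma holds for $n$. Write $a=a_n$, $m=m_n$, $w=w_n$ and $b=a_{n+1}$. Let $R$ be any box with $Q_{n+1}\subset R\subset[-b-2,b+2]^d$. Say that $V$ is *ready in $R$* if it has an $n$-droplet and an $(n,w+1)$-track in $R$.

**Claim 1.** *Let $V$ be ready in $R$, and let $Q_n+c\subset R$. Then the $n$-droplet can be moved to $c$ by steps, treating the coordinates one at a time in any prescribed order.*

*Proof.* Until coordinate $i$ is treated, the steps move only sites $y$ with $|y_i|\le a$. So they do not disturb the gates in direction $i$. The coordinates of the centre of the droplet never exceed $m+2$ in absolute value, and $w+1=a-m-2$. Hence, while coordinate $i$ is being treated, each gate in direction $i$ lies in a slice of the droplet.

A step transfers the contents of one gate from the front of the droplet to the back, which leaves the list of gates unchanged. The gate to be crossed is either open, or lies between two open gates of the list. In the latter case these lie in the slice directly behind the droplet and in the second slice in front. In both cases (b) applies. ∎

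**Claim 2.** *If $x\in R\setminus Q_n$ and $V\setminus\{x\}$ is ready in $R$, then $V$ realises $(x\ h)$ for every $h\in H_n$. If $x,y\in R\setminus Q_n$ are distinct and $V\setminus\{x,y\}$ is ready in $R$, then $V$ realises $(x\ y)$.*

*Proof.* By monotonicity we may assume that $x,h\notin V$. Choose $i$ with $|x_i|>a$. Move the droplet in the other coordinates until it is aligned with $x$, and then in coordinate $i$ until it is adjacent to $x$. None of these steps moves $x$. Either the gate in the slice containing $x$ is open, or the next gate is. By (a), we can swap $x$ with the image of $h$, and the first assertion follows by conjugation. The second follows since $(x\ y)=(x\ h_*)(y\ h_*)(x\ h_*)$. ∎

From now on, slices refer to $Q_{n+1}$. For a site $v$ in such a slice, let $v^*=\langle v,u\rangle u$ be the centre of that slice. A helper need not lie in a gate, so the next claim is needed to put a vacancy in one.

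**Claim 3.** *Let $V$ be ready in $Q_{n+1}$, and let $v\in V\cap S_{b+j}$, where $j\in\{1,2\}$ and $v\ne v^*$. Then $V$ realises $(v^*\ h)$ for every $h\in H_n$.*

*Proof.* We may assume that $v^*,h\notin V$. Move the $n$-droplet inside $Q_{n+1}$ to a centre $c$ with $\langle c,u\rangle=m$, at which it is aligned with $v$. Since $\|c\|_\infty\le m\le a$, it is also aligned with $v^*$. Now apply (a) and conjugation. ∎

Let $V$ have an $(n+1)$-droplet, and let $R$ be the smallest box containing $Q_{n+1}$ and the helpers.

*Proof of (a) for $n+1$.* If $v=v^*$, then $V\setminus\{x\}$ is ready in $R$, and Claim 2 applies. If $x=v^*$, then Claim 3 applies. Otherwise, let $s$ be a spare. Realise $(v^*\ s)$ by Claim 3, then $(x\ h)$ by Claim 2, and then $(v^*\ s)$ again.

*Proof of (b) for $n+1$.* We first treat the case in which each helper is the centre of its slice, using only four of the spares. In this case $V$ is ready in $R$.

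Put $\omega=\sigma_n^{-1}\sigma_{n+1}$. This permutation fixes every site of $Q_n$. On each line parallel to $u$, it shifts the sites of $(Q_{n+1}\cup S_{b+1})\setminus Q_n$ cyclically by one place. We write $\omega=t_k\cdots t_1$ as a product of transpositions, by carrying the last entry of each line backwards past all the others. We do this in two phases.

1. The lines that miss $Q_n$ are treated one after another.
2. The lines that meet $Q_n$ are treated in parallel: the exchange between two slices is completed on all of these lines before the next exchange begins.

Put $V_i=t_i\cdots t_1V$, and let $T_i$ be the support of $t_i$. We claim that for each $1\le i\le k$ there is a set $Z_i\subset R\setminus(Q_n\cup V_{i-1}\cup T_i)$ such that
$$|Z_i|\le2\qquad\text{and}\qquad(V_{i-1}\setminus T_i)\cup Z_i\text{ is ready in }R.\tag{9}$$

Consider first the gates in the directions other than $u$. They lie on lines that miss $Q_n$. Each vacancy of the original $(n,w)$-gates has moved by at most $u$, so it still lies in the corresponding $(n,w+1)$-gate. Removing $T_i$ closes at most one of these gates, and can do so only in the first phase.

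The gates in direction $u$ are affected only in the second phase. Their initial list is
$$(G_-,\,G_1,\dots,G_{2m},\,G_0,\,G_+),$$
where $G_1,\dots,G_{2m}$ lie in $Q_{n+1}$, and $G_0$ lies in $S_{b+1}$. If there are two helpers, then $G_-$ and $G_+$ are open. If there is one helper, then $G_\pm$ are absent and $G_0$ is open. While $G_0$ is being exchanged with $G_j$, the list is
$$(G_-,\,G_1,\dots,G_{j-1},\,*,\,*,\,G_{j+1},\dots,G_{2m},\,G_+),$$
and $T_i$ meets no gate other than the two starred ones. This list satisfies Definition 5.2 once both starred gates are open. So in either phase it suffices to open at most two gates, using sites outside $T_i$. This proves (9).

The final list is $(G_-,G_0,G_1,\dots,G_{2m},G_+)$, so $V_k$ is ready in $R$. Put $Z_0=Z_{k+1}=\emptyset$. For every $0\le i\le k$, the sets $Z_i$ and $Z_{i+1}$ are then disjoint from $V_i$, and both $V_i\cup Z_i$ and $V_i\cup Z_{i+1}$ are ready in $R$.

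We now realise $\omega$. To *patch* a site is to swap it with an unused spare, and to *unpatch* it is to repeat that swap. Suppose that $t_1,\dots,t_i$ have been performed and that exactly the sites of $Z_i$ are patched. Outside $Q_n$, the set of vacancies then agrees with $V_i\cup Z_i$. By Claim 2 we can carry out the following operations in turn:

- patch the sites of $Z_{i+1}\setminus Z_i$, using the track in $V_i\cup Z_i$;
- unpatch the sites of $Z_i\setminus Z_{i+1}$, using the track in $V_i\cup Z_{i+1}$;
- if $i<k$, perform $t_{i+1}$, using (9).

At most four spares are in use at any time, and each $t_i$ commutes with the patches in force when it is performed. The net permutation is therefore $\omega$. Since $V_k$ is ready in $R$, Claim 1 lets the $n$-droplet take one step in direction $u$. This realises $\sigma_n\omega=\sigma_{n+1}$.

In general, for each helper $v\ne v^*$ we first realise $(v^*\ s)$ by Claim 3, where $s$ is one of the two remaining spares. We then realise $\sigma=\sigma_{n+1}$ as above. The vacancy $\sigma v$ now lies in a slice at distance one or two from $Q_{n+1}+u$, and the centre of this slice is $\sigma v^*$. So Claim 3, translated by $u$ and applied in direction $u$ or $-u$, realises $(\sigma v^*\ \sigma s)$. Since $(\sigma v^*\ \sigma s)\,\sigma\,(v^*\ s)=\sigma$, this proves (b).

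*Counting permutations.* Each path that we have constructed is a concatenation of translates of paths for level $n$, run forwards or backwards. All of these are supported in $R$.

The permutation reached at a junction between two such pieces is determined by a bounded number of items:

- the direction $u$, the helpers, and the sites $x$ and $h$;
- the index $i$, and the current patches together with their spares;
- the transposition in progress, and the stage that it has reached;
- the destination and coordinate order of the current journey of the $n$-droplet, and its current centre.

Here it is essential that a step is a fixed permutation, whichever helpers are used to realise it. Each item takes at most $M^{O(1)}$ values. Every other term of the path is obtained from a junction permutation by composing it with a translate of an element of $\Pi_n$. We can therefore choose $\Pi_{n+1}$, independently of $V$, with $|\Pi_{n+1}|\le M^{O(1)}|\Pi_n|$. Since $N\le2M$, the lemma follows. ∎

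### 5.3. Proof of Proposition 5.1

Let $\rho$ be the probability that a $p$-random set has an $N$-droplet and does not contain $h_*$. Put $\varphi(s)=g_1(q(2s)^{d-1})$. Each list of gates in $Q_{n+1}$ has length $2m_n$, and each gate has at least $(2w_n)^{d-1}$ sites. So Lemma 3.1 and Harris' inequality give
$$\rho\ge(1-p)\,p^{|Q_0|}\prod_{n<N}\Big(p^2e^{-2m_n\varphi(w_n)}\Big)^d.$$

If $a_n\ge2M+3$, then $m_n\varphi(w_n)\le\int_{a_n}^{a_{n+1}}\varphi(s-2M-3)\,ds$, since $\varphi$ is decreasing. The remaining $m_n$ sum to at most $3M+3$, and we always have $\varphi(w_n)\le g_1(q)\le\log(1/p)$. By (5), $\int_0^\infty\varphi=\frac12\lambda q^{-1/(d-1)}$. Hence
$$\log\frac1\rho\le\frac{d\lambda}{p^{1/(d-1)}}+O\big(M\log(1/p)\big).\tag{10}$$

Take $L=2a_N+1$ and $B_0=Q_N$. Call a block *crossable* if each of its $dL$ axis-perpendicular slices contains a vacancy. Since $L\ge2M^2$, this fails with probability at most $dLe^{-pL^{d-1}}\le dLp^2=o(1)$.

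Let $\xi$ record which blocks of a $p$-random set are crossable, and call the corresponding points good. For good $z$, put $x_z=Lz+h_*$ and define $\nu_z$ as follows. The blocks are independent. In $B_z$, the set $A$ is $p$-random conditioned on having an $N$-droplet centred at $Lz$ and on not containing $x_z$. In each other block, it is $p$-random conditioned on being crossable or not, as prescribed by $\xi$. Then (S1) and (S2) hold.

Let $z$ and $z'=z+u$ be good. By Lemma 5.3(b), the droplet can take $L$ successive steps in direction $u$, using one helper from each slice of $B_{z'}$. The product $\pi$ of these steps exchanges $B_z$ and $B_{z'}$ by translation. So it takes $x_z$ to $x_{z'}$ and $\nu_z$ to $\nu_{z'}$. Thus (S3) holds with $\Delta=L|\Pi_N|$, and the proposition follows from (10) and Lemma 4.2. ∎

## 6. Crosses

Throughout this section $r\ge3$. We shall prove the following bound.

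**Proposition 6.1.** *If $r\ge3$ and $D\in\{D_s,D_b\}$, then $\log_{(r-1)}(1/D)\le(\lambda+o(1))p^{-1/\kappa}$.*

### 6.1. Filling faces

We need a version of the upper bound in (1) in which growth takes place one slice at a time. The argument is essentially that of [3, 16], and we include it because we need it in this particular form.

A *$k$-face* is a box $S$ that has side length one in $d-k$ specified coordinate directions, together with unit vectors $u_1,\dots,u_{d-k}$, one parallel to each of these directions. It is a *$k$-cube of side $s$* if its other sides all have length $s$. The face is *filled* by $A$ if the $r$-neighbour process, started from $A\cup\bigcup_i(S-u_i)$ and allowed to infect only sites of $S$, infects all of $S$. This is an increasing event, and it depends only on the sites in or adjacent to $S$.

Three facts follow directly from the definition.

- A face that is a union of filled faces, all with the same vectors, is filled.
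- A filled $k$-face stays filled when we add a slice in direction $v$, provided that this slice is filled as a $(k-1)$-face with the extra vector $v$.
- Every site of a $\kappa$-face $S$ starts with $r-1$ infected neighbours. So $S$ is filled as soon as $A$ meets $S$ or one of the sets $S+u_i$.

Let $\theta_j(s)$ be the probability that a $(\kappa+j)$-cube of side $s$ is filled. Put $L_0(\varepsilon)=p^{-2}$, and $L_j(\varepsilon)=\exp_{(j)}((\lambda+\varepsilon)p^{-1/\kappa})$ for $j\ge1$.

**Lemma 6.2.** *Let $\varepsilon>0$, and let $\delta>0$ be sufficiently small in terms of $\varepsilon$. There exists $c>0$ such that the following hold for all sufficiently small $p$.*

*(a) If $1\le j\le r-2$, then $\theta_j(s)\ge L_j(\varepsilon)^{-(\kappa+j)}$ for every $s$.*

*(b) If $1\le j\le r-2$ and $s\ge L_j(\varepsilon)$, then a $(\kappa+j)$-cube of side $s$ contains a filled $(\kappa+j)$-cube of side $\lceil s^\delta\rceil$, with the same vectors, with probability at least $1-\exp(-s^\delta)$.*

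*(c) If $0\le j\le r-2$ and $s\ge L_j(\varepsilon)$, then $\theta_j(s)\ge1-\exp(-s^c)$.*

*Proof.* We use induction on $j$, for all $\varepsilon$ simultaneously. For $j=0$ we have $1-\theta_0(s)\le e^{-ps}\le e^{-\sqrt s}$. Let $j\ge1$, and put $k=\kappa+j$.

To prove (a) for $j=1$, put $t=\lceil\log(1/p)\rceil$ and start from a fully infected $k$-cube of side $t$. To pass from side $it$ to side $(i+1)t$, add $t$ slices in each of the $k$ directions in turn, stopping early if side $s$ is reached. A slice is filled if $A$ meets it, or the next slice, or one of its translates by $u_1,\dots,u_{r-2}$. By Lemma 3.1 and Harris' inequality,
$$\theta_1(s)\ge p^{t^k}\exp\Big(-k(t+1)\sum_{i\ge1}g_{r-1}\big(q(it)^\kappa\big)\Big)\ge\exp\big(-k(\lambda+o(1))p^{-1/\kappa}\big).$$

For $j\ge2$, start from a single infected site. Passing from side $i$ to side $i+1$ requires $k$ slices, each of which is a union of at most $2^k$ $(k-1)$-cubes of side $i$. Put $L'=L_{j-1}(\varepsilon/2)$. We use (a) for $j-1$ when $i<L'$, and (c) for $j-1$ otherwise. This gives
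$$\theta_j(s)\ge p\prod_{i\ge1}\theta_{j-1}(i)^{k2^k}\ge e^{-O(L'\log L')}\ge e^{-L_{j-1}(\varepsilon)}=\frac1{L_j(\varepsilon)}.$$

For (b), note that $L_j(\varepsilon/2)\le L_j(\varepsilon)^{1-3\delta}$, since $\delta$ is small. The cube contains at least $s^{k(1-2\delta)}$ sub-cubes of side $\ell=\lceil s^\delta\rceil$ at pairwise distance at least three. These are filled independently, each with probability at least $s^{-k(1-3\delta)}$, by (a) for $\varepsilon/2$. This proves (b).

For (c), note that $\ell\ge L_{j-1}(\varepsilon)$. Consider the $(k-1)$-cubes of side $\ell$ in our cube, with either choice of the extra vector. There are at most $2ks^k$ of them. By (c) for $j-1$, they are all filled with probability at least $1-2ks^k\exp(-\ell^c)$. If they are, then the infection spreads from any sub-cube of side $\ell$ to its translates by unit vectors, and hence to the whole cube. Together with (b), this proves (c) with a smaller value of $c$. ∎

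### 6.2. Good blocks and stations

Fix $\varepsilon>0$, and fix $\delta<\min\{\varepsilon,1/2\}$ as in Lemma 6.2. Let $E$ be a $p'$-random set, where $p'=p-p^2$. We obtain a $p$-random set $A\supset E$ by adding each other site independently with probability $p^2/(1-p')$. The set $E$ will be the environment, and we shall always restore its vacancies to their places.

Let $L=\lceil L_{r-2}(\varepsilon)\rceil$, computed with $p'$ in place of $p$, and put
$$\ell=\lceil L^\delta\rceil,\qquad B_z=Lz+[0,L-1]^d,\qquad\Lambda_z=Lz+[-3L,3L]^d.$$
Call $z$ *good* if the following conditions hold.

- **(G1)** Every $(d-1)$-cube of side $L$ in $\Lambda_z$ contains a $(d-1)$-cube of side $\ell$, with the same vector, that is filled by $E$.
- **(G2)** Every $(d-2)$-cube of side $\ell$ in $\Lambda_z$ is filled by $E$.
- **(G3)** $|B_z\setminus E|\ge L^d/2$.

We apply Lemma 6.2(b) with $j=r-2$ to (G1), and Lemma 6.2(c) with $j=r-3$ to (G2). A union bound over $O(L^d)$ cubes, together with Markov's inequality for (G3), shows that $z$ is good with probability $1-o(1)$. Goodness depends only on the sites in or adjacent to $\Lambda_z$, so (S1) holds.

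Let $R$ be a box, and let $T\subset R$ be a $d$-dimensional cube of side $\ell$. Extending $T$ across $R$ in one coordinate direction gives a *bar*. The *cross* $X(T,R)$ is the union of the $d$ bars.

Choose a corner of $B_z$. Let $T_0\subset W\subset B_z$ be the cubes of sides $\ell$ and $\lceil L^{1/d}\ell\rceil$ that contain this corner. We make $W$ a store with at least $5^{-d}L\ell^d$ bays. The set $Y=W\cup X(T_0,B_z)$ is called a *station*, and its size is $J=O(L\ell^d)$. The stations at two opposite corners are disjoint, because $d\ge3$ and each site of a station is close to its corner in at least $d-1$ coordinates.

**Lemma 6.3.** *Let $z$ be good, let $Y$ be a station in $B_z$, and let $V\supset E\cup Y$. Then $V$ realises $(x\ y)$ for all distinct $x,y\in\Lambda_z\setminus(E\cup Y)$. Each term of the path is supported on $O(L\ell^d)$ sites of $\Lambda_z$.*

*Proof.* By monotonicity we may assume that $V=E\cup Y$. Every territory in this proof consists of $W$ and $O(1)$ crosses in $\Lambda_z$. It therefore has $O(L\ell^d)$ sites, and it contains $O(L\ell^{d-1})$ particles, which is less than the number of bays. Write $K\sim K'$ if clearings of $K$ and $K'$ are joined by repeated applications of Lemma 3.5, forwards or backwards, to such territories. Let $R$ be a box with $B_z\subset R\subset\Lambda_z$.

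*Sliding a cross.* Let $u$ be a unit vector, and let $T$ and $T+u$ be contained in $R$. Their crosses have the same bar in direction $u$. If $K$ is a territory that meets this bar, then we claim that
$$K\cup X(T,R)\sim K\cup X(T+u,R).\tag{11}$$

Let $I$ be the bar of $X(T,R)$ in a direction $v$ perpendicular to $u$, and consider the strip $(I+u)\setminus I$. Its part $(T+u)\setminus T$ already lies in the bar in direction $u$. The rest splits into $(d-2)$-cubes of side $\ell$, perpendicular to $u$ and $v$. Taken in order of distance from $T$, these are infected one after another, by (G2) with the vectors $u$ and $\pm v$. By Lemma 3.5, the left-hand side of (11) is therefore equivalent to the union of the two sides. By symmetry, so is the right-hand side.

*Reaching a cube.* Let $T\subset R$ be a cube of side $\ell$. Change the coordinates of $T_0$ one at a time, to obtain cubes $T_0,T_1,\dots,T_d=T$. Given a territory $K$, put
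$$K_i=K\cup\bigcup_{j<i}X(T_j,R).$$
Consecutive crosses share a bar, so each $K_i$ is a territory. Applying (11) repeatedly with the territory $K_i$, we can slide a cross from $T_{i-1}$ to $T_i$. This gives $K_i\sim K_{i+1}$ for $1\le i\le d$. Hence
$$K\cup X(T_0,R)=K_1\sim K_{d+1}\supset T.\tag{12}$$

*Extending the cross.* Let $R'\subset\Lambda_z$ be obtained from $R$ by adding a slice in direction $u$. By (G1), the new slice contains a $(d-1)$-cube $S$ of side $\ell$, with vector $u$, that is filled by $E$. Let $T\subset R$ be the cube of side $\ell$ that contains $S-u$. Then $X(T,R')=X(T,R)\cup S$.

Apply (12) with $K=W$, and then clear $S$ using Lemma 3.5. This gives
$$W\cup X(T_0,R)\sim K_d\cup X(T_d,R').$$
Now slide the extended cross back. By (11) for the box $R'$, we have, for $i=d,\dots,1$,
$$K_i\cup X(T_i,R')\sim K_i\cup X(T_{i-1},R')=K_{i-1}\cup X(T_{i-1},R').$$
Hence $W\cup X(T_0,R)\sim W\cup X(T_0,R')$.

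The identity is a clearing of $Y$. By extending repeatedly, we obtain $Y\sim W\cup X(T_0,\Lambda_z)$. Two applications of (12) then lead to a territory that contains both $x$ and $y$. The lemma follows from Corollary 3.6. ∎

### 6.3. Proof of Proposition 6.1

Let $\xi=E$, and let $Y_z^1$ and $Y_z^2$ be the stations at two opposite corners of $B_z$. If $z$ is good, then by (G3) we can choose disjoint sets
$$\{x_z\},\ Z_z^1,\ Z_z^2\subset B_z\setminus E,\qquad\text{with}\qquad Z_z^i\supset Y_z^i\setminus E\quad\text{and}\quad|Z_z^i|=J.$$
Let $\nu_z$ be the law of $A$ given $E$, conditioned on $Z_z^1\cup Z_z^2\subset A$ and $x_z\notin A$. Given $E$, this event has probability at least $\rho=p^{4J}/2$, so (S2) holds.

Let $z$ and $z'$ be adjacent and good. Let $\pi$ be a product of $2J+1$ disjoint transpositions that match $x_z$ with $x_{z'}$, and $Z_z^i$ with $Z_{z'}^i$ for $i=1,2$. Given $E$, the sites outside $E$ are independent and identically distributed. So $\pi$ takes $\nu_z$ to $\nu_{z'}$.

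To realise $\pi$, first apply Lemma 6.3 with the station $Y_z^1$, to perform the transpositions that involve $x_z$ and $Z_z^2$. The station $Y_{z'}^2$ is now vacant, and we apply Lemma 6.3 with it to perform the remaining transpositions.

Every term of this path is supported on $O(L\ell^d)$ sites of $Lz+[-4L,4L]^d$. Thus (S3) holds with $\log\Delta=O(L\ell^d\log L)$. By Lemma 4.2,
$$\log(1/D)=O(L\ell^d\log L)\le L^{1+2d\delta}.$$
Taking $r-2$ further logarithms, we obtain
$$\log_{(r-1)}(1/D)\le(1+2d\delta)(\lambda+\varepsilon+o(1))\,p^{-1/\kappa}.$$
Since $\delta<\varepsilon$ and $\varepsilon$ was arbitrary, the proposition follows. ∎

## 7. Proof of Theorems 1.1 and 1.2

*Proof of Theorem 1.1.* The lower bounds on $D$ are Propositions 5.1 and 6.1. For the upper bound, fix $\varepsilon\in(0,\lambda)$, let $C$ be given by Theorem 3.2, and put
$$n=\big\lfloor\exp_{(r-1)}\big((\lambda-\varepsilon)p^{-1/\kappa}\big)\big\rfloor,\qquad\ell=\lceil C\log n\rceil+1.$$
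The cube $[n]^d$ contains $\lfloor n/(7\ell)\rfloor^d$ disjoint translates of $[-3\ell,3\ell]^d$. By independence and Theorem 3.2,
$$\big(1-\mathbb P_p(\mathcal B_\ell)\big)^{\lfloor n/(7\ell)\rfloor^d}\ge\frac12.$$
Hence $\mathbb P_p(\mathcal B_\ell)=O((\ell/n)^d)$. Both $\ell$ and $1/p$ are $n^{o(1)}$, so Lemma 4.1 gives $D\le n^{-d+o(1)}$. Since $\varepsilon$ was arbitrary, this completes the proof. ∎

*Proof of Theorem 1.2.* Here $d\lambda=\pi^2/9$ and $M\log(1/p)=O(p^{-1/2}(\log(1/p))^{3/2})$. So the second inequality is Proposition 5.1.

For the first, take $\ell=\lceil q^{-1}\log(1/q)\rceil$. The components of a two-neighbour closure are internally filled rectangles. By the Aizenman–Lebowitz lemma [1], if $\mathcal B_\ell$ occurs, then $[-3\ell,3\ell]^2$ contains an internally filled rectangle to which Theorem 3.3 applies. There are $O(\ell^4)$ rectangles in this square, and $1/q=1/p+O(1)$. Therefore
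$$\mathbb P_p(\mathcal B_\ell)\le\exp\Big(-\frac{\pi^2}{9p}+O(p^{-1/2})\Big),$$
and the result follows from Lemma 4.1. ∎

## 8. Open problems

We do not know whether the logarithmic factor in Theorem 1.2 is needed. Our construction pays a polynomial factor at each level, and we expect that a constant factor would suffice.

**Conjecture 8.1.** *If $d=r=2$ and $D\in\{D_s,D_b\}$, then there exists $\mu\in\mathbb R$ such that*
$$\log\frac1{D(p)}=\frac{\pi^2}{9p}-\frac{\mu+o(1)}{\sqrt p}.$$

We suspect that $\mu$ is strictly smaller than the constant in the second term for the density of critical droplets [12]. Heuristically, the core of a moving droplet must visit the boundary of the droplet. This restricts the directions in which it can grow, and should cost entropy of order $p^{-1/2}$.

A second problem concerns the relaxation time of a box of side $n$ with reservoirs at its boundary. This is of order $n^2$ for each fixed $p$, by [15], and it would be interesting to find the sharp asymptotics of the prefactor as $p\to0$. Rare regions without droplets do not affect $D_s$ or $D_b$, but they would have to be controlled in that problem.
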